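\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand\bbR{\mathbb R}
\newcommand\bbC{\mathbb C}
\newcommand\Zup{\overline{\bbC_+}}
\newcommand\bE{\boldsymbol E}
\newcommand\bH{\boldsymbol H}
\newcommand\bn{\boldsymbol n}
\newcommand\bj{\boldsymbol j}
\newcommand\bm{\boldsymbol m}
\newcommand\bu{\boldsymbol u}
\newcommand\bv{\boldsymbol v}
\newcommand\bs{\boldsymbol s}
\newcommand\bBeta{\boldsymbol\beta}
\newcommand\cH{\mathcal H}
\newcommand\cQ{\mathcal Q}
\newcommand\cI{\mathcal I}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\sfa{\mathsf a}
\newcommand\sfb{\mathsf b}
\newcommand\pa{\partial}
\newcommand\In{\operatorname{in}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
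\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Debye Sources on Lipschitz Surfaces\\ and Estimates Uniform in the Wave Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the generalized Debye source equations for scattering from a
perfect conductor, with two extra conditions for each handle, are uniquely
solvable in $L^2$ on every Lipschitz surface and for every wave number $k$ in
the closed upper half plane, zero included. The sources are bounded by the
tangential components of the field they represent, with a constant independent
of $k.$ Hence the inverse of the integral operator is never larger than a fixed
multiple of the solution operator of the physical problem. The proof rests on a
new boundary estimate, which also gives the sharp bound for the Helmholtz
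interior impedance problem on all Lipschitz domains. Finally, we construct a
smooth torus for which the system with two scalar unknowns alone is singular at
a point of the open upper half plane. This answers a question of Epstein and
Greengard.
\end{abstract}

\section*{Introduction}

Let $D\subset\bbR^3$ be a bounded obstacle with boundary $\Gamma$ and connected
exterior $\Omega.$ A time harmonic electromagnetic field satisfies
\[
\nabla\times\bE=ik\bH,\qquad \nabla\times\bH=-ik\bE,\qquad
\nabla\cdot\bE=\nabla\cdot\bH=0,
\]
where $k$ belongs to $\Zup=\{\Im k\ge0\}.$ If $D$ is a perfect conductor, then
$\bn\times\bE$ and $\bn\cdot\bH$ are prescribed on $\Gamma.$ Epstein and
Greengard \cite{EG} represented the outgoing solutions by two scalar densities
on $\Gamma,$ the generalized Debye sources. Their main theorem states that, if
$\Gamma$ is smooth and simply connected, the resulting equation of the second
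kind is uniquely solvable for all $k\in\Zup.$

Three issues are left by this theorem. The first is topology. For total genus
$g>0,$ the two scalar systems of \cite{EG} are invertible outside discrete sets
$E_+$ and $F_+,$ and it is asked there whether $E_+$ meets $\Zup.$ Epstein,
Greengard and O'Neil \cite{EGO1,EGO2} avoided these sets by adding $2g$ unknowns
and $2g$ circulation or flux conditions. They thereby obtained unique
solvability and good low frequency behavior on smooth surfaces of any genus.

The second issue is smoothness. The analysis in \cite{EG,EGO1,EGO2} is
pseudodifferential, as is natural for equations of the second kind; the recent
formulations in \cite{PT} also concern smooth obstacles. A numerical adaptation
of Debye sources to piecewise smooth bodies was proposed in \cite{CB}. On
Lipschitz surfaces, Ros\'en's spin integral equation \cite{Ro}, which has eight
scalar unknowns, is invertible on $L^2$ for $k\in\Zup\setminus\{0\},$ but not at
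$k=0.$

The third issue is quantitative. Invertibility at each $k$ does not prevent the
inverse from being very large, at high frequencies, for reasons unrelated to the
scattering problem. Just as for the acoustic combined field equation
\cite{CGLS,BSW}, this is a question about an interior impedance problem. For the
Helmholtz equation the sharp bound for that problem is known on Lipschitz
domains that are star-shaped with respect to a ball, and on smooth domains, where
Baskin, Spence and Wunsch \cite{BSW} deduced it from the work of Bardos, Lebeau
and Rauch \cite{BLR}. On general Lipschitz domains the known bounds lose powers
of $k$ \cite{Sp}, and the sharp bound is listed as an open problem in
\cite[Remark~2.15]{DMS}. For Maxwell's equations there are sharp bounds on
star-shaped domains \cite{HMP,CMS}, and there are decay estimates \cite{Ph} and
polynomial bounds \cite{MS} on smooth domains. A surface of positive genus is of
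course never star-shaped.

We address the three issues together. Theorem~\ref{main} gives unique
solvability on every Lipschitz surface and for every $k\in\Zup,$ together with a
bound for the sources whose constant does not depend on $k.$ It is derived from
Theorem~\ref{trace}, which says that at high frequency the tangential components
of a Maxwell field control the whole field, uniformly in $k,$ on either side of
any Lipschitz surface. The same argument settles the problem from \cite{DMS}
(Theorem~\ref{helm}). Theorem~\ref{torus} shows that $E_+$ and $F_+$ can meet
the upper half plane, so that the main theorem of \cite{EG}, in its original
form, is false in genus one.

The new ingredient is Proposition~\ref{key}. For the wave equation on smooth
domains, an estimate of this type was proved microlocally by Lasiecka and
Triggiani \cite{LT}. We use only the fact that a solution, extended by zero,
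lies on one side of a graph. This makes a certain function of the transverse
frequency holomorphic in a half plane. A dispersion relation of Kramers--Kronig
type then expresses the troublesome term in the Rellich identity through
frequencies at which the equation is elliptic.

The results are stated in vector notation in Section~\ref{s.pc}. Exterior
forms are introduced in Section~\ref{s.forms}, and the proofs occupy
Sections~\ref{s.key}--\ref{s.torus}.

\section{Geometric Preliminaries}

From now on $D$ is a bounded open set, with finitely many components, whose
boundary $\Gamma$ is locally a Lipschitz graph with $D$ on one side. We assume
that $\Omega=\bbR^3\setminus\overline D$ is connected, and fix a ball $B_R$
containing $\overline D.$ The normal $\bn$ points into $\Omega.$ Limits from
$\Omega$ and $D$ are marked $+$ and $-,$ and a subscript $t$ denotes a
tangential part. We write $\|\cdot\|_\Gamma$ for the norm in $L^2(\Gamma).$
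Unless otherwise indicated, $c$ and $C$ are positive constants depending only on
the geometry.

\begin{definition}
A field that is smooth on one side of $\Gamma$ is \emph{regular} if it has
nontangential limits almost everywhere, and its nontangential maximal function,
taken over truncated cones, belongs to $L^2(\Gamma).$ A Maxwell field in
$\Omega$ is \emph{outgoing} if it is $O(|x|^{-1})$ and
\[
|\bH\times\hat x-\bE|+|\hat x\times\bE-\bH|=O(|x|^{-2}),\qquad \hat x=x/|x|.
\]
For $k=0$ we require instead that it be $O(|x|^{-2}),$ and that $\bn\cdot\bE$ and
$\bn\cdot\bH$ have mean zero on each component of $\Gamma.$
\end{definition}

Regular fields are square integrable up to $\Gamma,$ and the divergence theorem
applies to linear and quadratic expressions in them whose divergence is
integrable; see \cite{Ve,MMP}. In particular a regular Maxwell field satisfies
\begin{equation}\label{stokes}
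\nabla_\Gamma\cdot(\bE\times\bn)=ik\,\bn\cdot\bH,\qquad
\nabla_\Gamma\cdot(\bH\times\bn)=-ik\,\bn\cdot\bE
\end{equation}
in $H^{-1}(\Gamma).$ The mean zero condition is therefore automatic if $k\ne0.$

Let $L^2_0$ and $H^{-1}_0$ be the subspaces of $L^2(\Gamma)$ and
$H^{-1}(\Gamma)$ that annihilate the locally constant functions. The surface
Laplacian is an isomorphism from $H^1(\Gamma),$ modulo locally constant
functions, onto $H^{-1}_0.$ We denote its inverse by $R_0.$ The square
integrable tangent fields have the orthogonal decomposition
\begin{equation}\label{hodge}
L^2_t=\nabla_\Gamma H^1\oplus(\bn\times\nabla_\Gamma H^1)\oplus\cH,\qquad
\cH=\{\bBeta:\ \nabla_\Gamma\cdot\bBeta=\nabla_\Gamma\cdot(\bn\times\bBeta)=0\}.
\end{equation}
Let $S_k$ be the single layer potential with kernel
$g_k(x)=e^{ik|x|}/4\pi|x|.$ We write $G_0$ for the trace of $S_0$ on $\Gamma,$
and $K_0$ for the principal value of $\bn\cdot\nabla S_0.$ The following facts
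are taken from \cite{CMM,Ve,Mi}; see also \cite{CGLS}.

\begin{lemma}\label{layer}
For $\phi\in L^2(\Gamma)$ the fields $S_k\phi$ and $\nabla S_k\phi$ are regular
on both sides of $\Gamma,$ their boundary values are bounded operators on
$L^2(\Gamma),$ and $(\nabla S_k\phi)_+-(\nabla S_k\phi)_-=-\phi\,\bn.$ The
operator $G_0$ is positive, and is an isomorphism from $L^2$ to $H^1$ and from
$H^{-1}$ to $L^2.$ The operator $\frac12-K_0$ is an isomorphism of $L^2,$ and
preserves the integral over each component of $\Gamma.$
\end{lemma}

The boundary values of $S_k$ and of $\nabla S_k-\nabla S_0$ have weakly singular
kernels, so they are compact operators, entire in $k.$ If $r\in L^2_0$ and $G_0r$
is locally constant, then positivity gives $r=0.$ Counting codimensions, we see
that
\begin{equation}\label{gradiso}
\nabla_\Gamma G_0:L^2_0\to\nabla_\Gamma H^1\quad\text{is an isomorphism.}
\end{equation}

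If $g$ is the total genus of $\Gamma,$ then $H^1_{\rm dR}(D)$ and
$H^1_{\rm dR}(\Omega)$ both have dimension $g.$ We fix real vector fields
$\theta_l,\omega_l\in C_c^\infty(\bbR^3),$ $1\le l\le g.$ The $\theta_l$ are curl
free near $\overline D$ and represent a basis of $H^1_{\rm dR}(D)$; the
$\omega_l$ are curl free near $\overline\Omega$ and represent a basis of
$H^1_{\rm dR}(\Omega).$ Compact support can be arranged because the exterior of
a ball is simply connected.

\begin{lemma}\label{top}
The space $\cH$ has dimension $2g.$ The integrals
$\int_\Gamma(\bn\times\bBeta)\cdot\theta_l$ and
$\int_\Gamma(\bn\times\bBeta)\cdot\omega_l$ are linear coordinates on it.
\end{lemma}

\begin{proof}
As $\bn\times\cH=\cH,$ it suffices to show that the tangential traces of the
$\theta_l$ and $\omega_l$ form a basis of $Z/\nabla_\Gamma H^1,$ where
$Z=\nabla_\Gamma H^1\oplus\cH.$ If $\bBeta\in Z,$ then
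$\nabla\times S_0(\bn\times\bBeta)$ is regular and curl free off $\Gamma,$ and
jumps by $\bBeta.$ On each side it is a gradient plus a combination of the
$\theta_l,$ respectively the $\omega_l.$ So the traces span. If
$\sum c_l'\omega_{l,t}-\sum c_l\theta_{l,t}=\nabla_\Gamma\phi,$ extend $\phi$ to
an element of $H^1(D).$ The field equal to $\sum c_l\theta_l+\nabla\phi$ in $D$
and to $\sum c'_l\omega_l$ in $\Omega$ is curl free in $\bbR^3,$ hence a
gradient. Thus all the coefficients vanish.
\end{proof}

\section{The Perfect Conductor}\label{s.pc}

We use the representation of \cite{EG}. Given
$\bs=(r,q,\bj_H)\in\cX=L^2_0\times L^2_0\times\cH,$ put
\[
\bj=ik(\nabla_\Gamma R_0r-\bn\times\nabla_\Gamma R_0q)+\bj_H,\qquad
\bm=\bn\times\bj,
\]
\begin{equation}\label{rep}
\bE=ikS_k\bj-\nabla S_kr-\nabla\times S_k\bm,\qquad
\bH=ikS_k\bm-\nabla S_kq+\nabla\times S_k\bj.
\end{equation}
Since $\nabla_\Gamma\cdot\bj=ikr$ and $\nabla_\Gamma\cdot\bm=ikq,$ this is a
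regular Maxwell field on both sides of $\Gamma.$ It is outgoing in $\Omega$; the
mean zero condition at $k=0$ follows by continuity in $k.$ With the notation
\[
\bu=\bE_t,\qquad \bv=\bH\times\bn,
\]
Lemma~\ref{layer} gives the jump relations
\begin{equation}\label{jump}
\bu_+-\bu_-=\bv_+-\bv_-=-\bj,\qquad
\bn\cdot(\bE_+-\bE_-)=r,\qquad\bn\cdot(\bH_+-\bH_-)=q.
\end{equation}

\begin{definition}
The \emph{conductor data} of a regular outgoing field are $(f,h,\sfa,\sfb),$
where
\[
f=G_0\nabla_\Gamma\cdot\bE_t,\quad h=\bn\cdot\bH,\quad
\sfa_l=\int_\Gamma(\bn\times\bE)\cdot\theta_l\,dA,\quad
\sfb_l=\int_\Omega\bH\cdot\omega_l\,dV.
\]
They lie in $\cY=G_0(H^{-1}_0)\times L^2_0\times\bbC^g\times\bbC^g.$ We let
$\cQ(k)\bs$ be the conductor data of the exterior field \eqref{rep}, and set
$\cI(k)\bs=\bu_++\bv_+.$
\end{definition}

The first two rows of $\cQ(k)$ form the hybrid system of \cite{EG}. The others
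are averaged forms of the circulation and flux conditions of \cite{EGO1,EGO2}.
The divergence theorem gives
\begin{equation}\label{flux}
\int_\Gamma(\bn\times\bE)\cdot\omega_l\,dA=-ik\,\sfb_l.
\end{equation}
To solve a scattering problem one prescribes $f,h,\sfa$ to be the negatives of
the corresponding quantities for the incident field, and
$\sfb_l=(ik)^{-1}\int_\Gamma(\bn\times\bE^{\In})\cdot\omega_l.$ Then
\eqref{stokes}, \eqref{flux} and Lemma~\ref{top} imply that
$\bE_t=-\bE^{\In}_t.$ If the incident field is a solution in all of $\bbR^3,$
then $\sfb_l=-\int_\Omega\bH^{\In}\cdot\omega_l,$ and no division by $k$ occurs.

We measure sources and data by the norms
\begin{align*}
\|\bs\|_k&=\|r\|_\Gamma+\|q\|_\Gamma+\|\bj\|_\Gamma,\\
\|(f,h,\sfa,\sfb)\|_k&=\|f\|_\Gamma+\|h\|_\Gamma+|k|\,\|h\|_{H^{-1}}
+|\sfa|+(1+|k|)|\sfb|.
\end{align*}
For bounded $k$ these are uniformly equivalent to the usual norms. The first is
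comparable to the $L^2$ norm of the jump of $(\bE,\bH).$ By \eqref{stokes},
\eqref{hodge}, \eqref{flux} and Lemmas~\ref{layer} and~\ref{top}, the second
satisfies
\begin{equation}\label{datanorm}
c\|(f,h,\sfa,\sfb)\|_k\le\|\bE_t\|_\Gamma+\|\bn\cdot\bH\|_\Gamma+|\sfb|
\le C\|(f,h,\sfa,\sfb)\|_k.
\end{equation}
Let $\Lambda(k)$ be the least constant for which all regular outgoing fields
satisfy
\[
\|\bn\times\bH\|_\Gamma\le\Lambda(k)\big(\|\bE_t\|_\Gamma+\|\bn\cdot\bH\|_\Gamma+|\sfb|\big).
\]
This is the norm of the map from boundary data to surface current. It is a
property of the scattering problem, independent of any representation.

\begin{theorem}\label{main}
Let $\Gamma$ be a Lipschitz boundary of any genus, and let $k\in\Zup.$
\begin{enumerate}
\item[(i)] The operators $\cQ(k):\cX\to\cY$ and $\cI(k):\cX\to L^2_t$ are
isomorphisms. They are entire in $k,$ and $\cQ(0)^{-1}\cQ(k)$ is the identity
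plus a compact operator. Every regular outgoing field has a unique
representation \eqref{rep}.
\item[(ii)] With $C$ independent of $k,$
\begin{equation}\label{unif}
\|r\|_\Gamma+\|q\|_\Gamma+\|\bj\|_\Gamma\le C\,\|\bE_{+,t}+\bH_+\times\bn\|_\Gamma.
\end{equation}
The best constant in \eqref{unif} is also bounded below, independently of $k.$
\item[(iii)] In the norms $\|\cdot\|_k,$ with $c$ and $C$ independent of $k,$
\[
c\Big(1+\frac{\Lambda(k)}{1+|k|}\Big)\le\|\cQ(k)^{-1}\|\le C\,(1+\Lambda(k)).
\]
\end{enumerate}
\end{theorem}

No hypothesis about trapped rays is made. Part (ii) says that the Debye equation
for an absorbing obstacle has a uniformly bounded inverse in every geometry.
Part (iii) says that, for a perfect conductor, the inverse is large only when the
physical problem is itself ill conditioned. The high frequency part of the
theorem comes from the next result.

\begin{theorem}\label{trace}
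Let $O$ be $D$ or $\Omega.$ There are $k_0$ and $C$ such that, if $k\in\Zup$ and
$|k|\ge k_0,$ every regular Maxwell field in $O,$ outgoing if $O=\Omega,$
satisfies
\[
\|(\bE,\bH)\|_{L^2(O\cap B_R)}+\|(\bE,\bH)\|_\Gamma\le
C\big(\|\bn\times\bE\|_\Gamma+\|\bn\times\bH\|_\Gamma\big).
\]
\end{theorem}

Plane waves in $D$ show that the constant cannot tend to zero as $k\to\infty.$
The scalar analogue holds in every dimension.

\begin{theorem}\label{helm}
Let $O\subset\bbR^N,$ $N\ge2,$ be a bounded Lipschitz domain with outer normal
$\nu,$ and let $k_1>0.$ There is a constant $C=C(O,k_1)$ with the following
property. If $k\ge k_1$ and $u\in H^1(O)$ solves $\Delta u+k^2u=-f$ in $O,$
$\pa_\nu u-iku=h$ on $\pa O,$ then
\[
\|\nabla u\|_{L^2(O)}+k\|u\|_{L^2(O)}\le C\big(\|f\|_{L^2(O)}+\|h\|_{L^2(\pa O)}\big).
\]
\end{theorem}

The power of $k$ here is optimal on every domain; see the discussion in
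\cite[\S1.1]{BSW}. Our last result concerns the systems with $\bj_H=0.$ In
\cite{EG}, $E_+$ is the set of $k$ for which
$(r,q)\mapsto(\bn\cdot\bE_+,\bn\cdot\bH_+)$ fails to be invertible, and $F_+$ is
the corresponding set for $(r,q)\mapsto(f,h).$

\begin{theorem}\label{torus}
There is a smooth torus of revolution for which $E_+\cap F_+$ contains a point
of the open upper half plane.
\end{theorem}

\section{The Exterior Form Representation}\label{s.forms}

Forms allow us to prove Theorems~\ref{trace} and~\ref{helm} at the same time.
Let $U=(\xi,\eta)$ consist of a $p$-form and a $(p+1)$-form on $\bbR^N.$ For
$a\in\bbR^N$ define
\[
A(a)U=(i_a\eta,\ a\wedge\xi),\qquad B(a)U=(i_a\xi,\ a\wedge\eta).
\]
The matrix $A(a)$ is symmetric, and the anticommutation rules for $\wedge$ and
$i$ give
\begin{equation}\label{alg}
A(b)A(a)+B(a)^*B(b)=(a\cdot b)I,\qquad B(a)A(b)+B(b)A(a)=0.
\end{equation}
Hence $|A(a)U|^2+|B(a)U|^2=|a|^2|U|^2$ and $A(a)^3=|a|^2A(a),$ so the eigenvalues
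of $A(a)$ lie in $\{0,\pm|a|\}.$

For $N=3$ and $p=1,$ let $\xi$ correspond to $\bE$ and $\eta$ to $\bH.$ Maxwell's
equations become
\[
A(\nabla)U=ikU,\qquad B(\nabla)U=0.
\]
On $\Gamma$ we have $|A(\bn)U|^2=|\bu|^2+|\bv|^2.$ An outgoing field satisfies
$A(\hat x)U-U=O(|x|^{-2}).$

Inner products are linear in the first argument. We define the energy flux and
the stress by
\[
P(a)=\langle A(a)U,U\rangle,\qquad
\Theta(a,b)=2\Re\langle A(a)U,A(b)U\rangle-(a\cdot b)|U|^2.
\]
By \eqref{alg},
\begin{equation}\label{theta}
\Theta(a,b)=\Re\langle A(a)U,A(b)U\rangle-\Re\langle B(a)U,B(b)U\rangle.
\end{equation}
If $B(\nabla)U=0,$ then \eqref{alg} gives
$\sum_jA(e_j)A(b)\pa_jU=\pa_bU.$ Therefore, for constant $b,$
\begin{equation}\label{cons}
\sum_j\pa_jP(e_j)=2\Re\langle A(\nabla)U,U\rangle,\qquad
\sum_j\pa_j\Theta(e_j,b)=2\Re\langle A(\nabla)U,A(b)U\rangle.
\end{equation}

Let $O$ be a Lipschitz open set with outer normal $\nu$ and compact boundary
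$\Gamma\subset B_R.$ We write $\|\cdot\|_O$ for the norm in $L^2(O\cap B_R).$ Fix
finitely many real functions $\chi\in C_c^\infty(B_R)$ whose squares sum to $1$
on $\Gamma,$ each supported in a cylinder where, in suitable orthogonal
coordinates, $O=\{x_N<\psi(x')\}$ with $\psi$ Lipschitz. Put $e=e_N,$ so that
$\nu\cdot e\ge c$ there. If $U$ is regular and $B(\nabla)U=0,$ the divergence
theorem applied to $\chi^2\Theta(\cdot,e)$ gives the Rellich identity
\begin{multline}\label{rellich}
\int_\Gamma\chi^2(\nu\cdot e)|U|^2=2\Re\int_\Gamma\chi^2\langle A(\nu)U,A(e)U\rangle\\
-\int_O\Theta(\nabla\chi^2,e)-2\Re\int_O\chi^2\langle A(\nabla)U,A(e)U\rangle.
\end{multline}

The next lemma contains the classical estimates of Poynting and Morawetz. A
similar truncation of the Morawetz multiplier appears in \cite{CM}.

\begin{lemma}\label{energy}
Let $O$ be $D$ or $\Omega,$ let $k\in\Zup,$ and let $U$ be a regular Maxwell
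field in $O,$ outgoing if $O=\Omega.$ Then
\begin{equation}\label{poynting}
2\Im k\int_O|U|^2\le-\int_\Gamma P(\nu)\le\|A(\nu)U\|_\Gamma^2,
\end{equation}
\begin{equation}\label{morawetz}
\|U\|_O\le C\|U\|_\Gamma.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{cons}, $P$ has divergence $-2\Im k\,|U|^2.$ On large spheres
$P(\hat x)\ge-\frac12|A(\hat x)U-U|^2=O(|x|^{-4}),$ and the first inequality
follows. The second holds because $A(\nu)$ has eigenvalues in $\{0,\pm1\}.$

For Maxwell fields $\tr\Theta=|U|^2.$ Let $w=\max(|x|,R).$ The vector field
$\Theta(\cdot,x)-wP$ has divergence
\[
|U|^2-P(\nabla w)+2\Im k\,\big(w|U|^2-P(x)\big).
\]
This is non-negative, and is at least $|U|^2$ in $B_R.$ For $|x|>R$ the radial
component of the vector field is
\[
\tfrac12|x|\big(|A(\hat x)U-U|^2-3|B(\hat x)U|^2\big).
\]
It is $O(|x|^{-3}),$ since $B(\hat x)U=B(\hat x)(U-A(\hat x)U).$ Integrating over
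$O$ gives \eqref{morawetz}.
\end{proof}

\section{The Boundary Estimate}\label{s.key}

Identity \eqref{rellich} bounds $\|U\|_\Gamma$ by $\|A(\nu)U\|_\Gamma$ and
$\|U\|_O,$ while \eqref{morawetz} bounds $\|U\|_O$ by $\|U\|_\Gamma.$ To combine
them we need a small constant in the first bound.

\begin{proposition}\label{key}
For each $\delta>0$ there are $C_\delta$ and $\kappa_\delta,$ depending only on
$\delta$ and $O,$ with the following property. If $\kappa\in\bbR,$
$|\kappa|\ge\kappa_\delta,$ and $U$ is a regular solution of
\[
A(\nabla)U=i(\kappa U+F),\qquad B(\nabla)U=0\qquad\text{in }O,
\]
then
\[
\|U\|_\Gamma^2\le C_\delta\big(\|A(\nu)U\|_\Gamma^2+\|F\|_O^2\big)+\delta\|U\|_O^2.
\]
\end{proposition}

\begin{proof}
Replacing $A$ by $-A$ preserves \eqref{alg}, so we may assume $\kappa\ge1.$ Set
\[
X=\|U\|_\Gamma+\|U\|_O+\|F\|_O,\qquad Y=\|A(\nu)U\|_\Gamma+\|F\|_O\le X.
\]
Fix one of the functions $\chi.$ As $\langle U,A(e)U\rangle$ is real, $\kappa$
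drops out of \eqref{rellich}, and
\begin{equation}\label{step0}
c\|\chi U\|_\Gamma^2\le\Big|\int_O\Theta(\nabla\chi^2,e)\Big|+CXY.
\end{equation}
We show that the integral on the right is small.

\emph{Step 1: extension by zero.} Let
\[
V=\chi U1_O,\qquad W=A(\nabla\chi)U1_O,\qquad W'=B(\nabla\chi)U1_O,
\]
and let $\sigma$ be surface measure on $\Gamma.$ Since $\nabla1_O=-\nu\sigma,$
\begin{equation}\label{eqV}
-iA(\nabla)V-\kappa V=J_0+J_1\sigma,\qquad
J_0=-iW+\chi F1_O,\quad J_1=i\chi A(\nu)U.
\end{equation}
Call a distribution a \emph{remainder} if it has the form $F_0+F_1\sigma,$ is
supported in the support of $\chi,$ and
$\|F_0\|_{L^2}+\|F_1\|_\Gamma\le CX.$ Then \eqref{eqV}, the equation
$B(\nabla)U=0,$ and the second identity in \eqref{alg} show that
\begin{equation}\label{rem}
-iA(\nabla)V=\kappa V+\mathcal R_1,\qquad
-iB(\nabla)V=\mathcal R_2,\qquad
-iB(\nabla)W=-\kappa W'+\mathcal R_3,
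\end{equation}
where the $\mathcal R_i$ are remainders.

Let a hat denote the Fourier transform in $x_N$ alone, with dual variable
$\tau$; the norms of such transforms are taken in $L^2(dx').$ The transform of
$F_1\sigma$ is
\[
e^{-i\tau\psi(x')}\widetilde F_1(x'),\qquad\text{where }
\widetilde F_1(x')=\sqrt{1+|\nabla\psi|^2}\,F_1(x',\psi(x')).
\]
Thus a remainder satisfies
$\|\widehat{\mathcal R}(\tau)\|\le\|\widehat F_0(\tau)\|+CX.$ If $\Pi$ is the
projection onto the frequencies $|\tau|\le2\kappa,$ it follows that
\begin{equation}\label{low}
\|\Pi\mathcal R\|_{L^2}\le C\kappa^{1/2}X.
\end{equation}
Now take the full Fourier transform, with dual variable $\zeta=(\zeta',\tau),$ of
the first two equations in \eqref{rem}, and use
$A(\zeta)^2+B(\zeta)^*B(\zeta)=|\zeta|^2.$ For $|\tau|\ge2\kappa$ this gives
$\frac12|\tau|\,\|\widehat V(\tau)\|\le\|\widehat{\mathcal R}_1(\tau)\|+\|\widehat{\mathcal R}_2(\tau)\|.$
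Hence
\begin{equation}\label{high}
\|(I-\Pi)V\|_{L^2}\le C\kappa^{-1/2}X.
\end{equation}

\emph{Step 2: the stress in terms of frequencies.} Write $D_N=-i\pa_{x_N}.$ By
\eqref{alg}, $\tau I=A(e)A(\zeta)+B(\zeta)^*B(e).$ Plancherel's theorem,
\eqref{rem} and \eqref{low} therefore give
\[
\kappa^{-1}\langle D_N\Pi V,W\rangle=
\langle\Pi V,A(e)W\rangle-\langle B(e)\Pi V,W'\rangle+O(\kappa^{-1/2}X^2).
\]
By \eqref{high} we may delete $\Pi$ on the right. Taking real parts and using
\eqref{theta}, we obtain
\begin{equation}\label{step2}
\kappa^{-1}\Re\langle D_N\Pi V,W\rangle=
\frac12\int_O\Theta(\nabla\chi^2,e)+O(\kappa^{-1/2}X^2).
\end{equation}

\emph{Step 3: a holomorphic function.} For each real $\tau,$ \eqref{eqV} reads
\[
\big(A(-i\nabla',\tau)-\kappa\big)\widehat V(\tau)=
\widehat J_0(\tau)+e^{-i\tau\psi}\widetilde J_1.
\]
Both $\widehat V(\tau)$ and the right hand side are in $L^2(dx'),$ and
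$\|\widetilde J_1\|\le CY.$ Put
\[
\Phi(\tau)=\langle\widehat V(\tau),e^{-i\tau\psi}\widetilde J_1\rangle.
\]
The operator on the left of the equation is self adjoint, so
\begin{equation}\label{imphi}
\Im\Phi(\tau)=-\Im\langle\widehat V(\tau),\widehat J_0(\tau)\rangle.
\end{equation}
If $|\tau|\ge2\kappa,$ the eigenvalues $0,\pm|\zeta|$ of $A(\zeta)$ are at
distance at least $\kappa$ from $\kappa.$ Consequently
\begin{equation}\label{ellphi}
|\Phi(\tau)|\le C\kappa^{-1}\big(\|\widehat J_0(\tau)\|+Y\big)Y,\qquad|\tau|\ge2\kappa.
\end{equation}
Finally, $V$ vanishes above the graph of $\psi,$ and so
\[
\Phi(\tau)=\int_0^\infty e^{i\tau s}
\int\langle V(x',\psi(x')-s),\widetilde J_1(x')\rangle\,dx'\,ds.
\]
The inner integral is square integrable in $s.$ Thus $\Phi$ belongs to the Hardy
space $H^2$ of the upper half plane.

\emph{Step 4: a dispersion relation.} Fix a real, even function
$\gamma_0\in C_c^\infty(\{1<|t|<2\})$ with
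$\pi^{-1}\int\gamma_0(t)t^{-2}dt=1.$ The Cauchy integral
$\pi^{-1}\int\gamma_0(t)(t-z)^{-1}dt$ belongs to $H^2,$ and has boundary values
$\mu_0+i\gamma_0.$ The function $\mu_0$ is real, smooth, bounded and odd, and
$\mu_0'(0)=1.$ For a parameter $M\ge4,$ set
\[
\mu(\tau)=M\kappa\,\mu_0(\tau/M\kappa),\qquad
\gamma(\tau)=M\kappa\,\gamma_0(\tau/M\kappa).
\]
Then $|\mu|\le CM\kappa,$ and $|\mu(\tau)-\tau|\le C\kappa M^{-2}$ for
$|\tau|\le2\kappa.$ With \eqref{high}, this gives
\begin{equation}\label{approx}
\kappa^{-1}\|\mu(D_N)V-D_N\Pi V\|_{L^2}\le C\big(M^{-2}+M\kappa^{-1/2}\big)X.
\end{equation}
The product of two $H^2$ functions has integral zero, so
$\int(\mu+i\gamma)\Phi\,d\tau=0.$ Taking imaginary parts and using \eqref{imphi},
we find that
\[
2\pi\Im\langle\mu(D_N)V,J_0\rangle=\int\gamma\,\Re\Phi\,d\tau.
\]
The estimate \eqref{ellphi} holds on the support of $\gamma.$ Moreover
$\|\gamma\|_{L^1}\le C(M\kappa)^2,$ $\|\gamma\|_{L^2}\le C(M\kappa)^{3/2},$ and
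$\|J_0\|_{L^2}\le CX.$ Therefore
\[
\kappa^{-1}\big|\Im\langle\mu(D_N)V,J_0\rangle\big|\le
C\big(M^2Y^2+M^{3/2}\kappa^{-1/2}XY\big)\le CM^2XY.
\]
We now apply \eqref{approx}, and recall that $J_0=-iW+\chi F1_O.$ The term
containing $F$ contributes $O(XY),$ so
\begin{equation}\label{step4}
\kappa^{-1}\big|\Re\langle D_N\Pi V,W\rangle\big|\le
CM^2XY+C\big(M^{-2}+M\kappa^{-1/2}\big)X^2.
\end{equation}

Combine \eqref{step0}, \eqref{step2} and \eqref{step4}, and sum over $\chi.$ For
$\kappa\ge M^6$ we obtain
\[
\|U\|_\Gamma^2\le CM^6Y^2+CM^{-2}X^2,
\]
with $C$ independent of $M.$ For large $M$ the part of $X^2$ involving
$\|U\|_\Gamma$ can be absorbed on the left, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trace}]
By \eqref{morawetz} it suffices to bound $\|U\|_\Gamma.$ If $\Im k\ge1,$ then
\eqref{rellich} gives
\[
\|U\|_\Gamma^2\le C\|A(\nu)U\|_\Gamma\|U\|_\Gamma+C\Im k\,\|U\|_O^2,
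\]
and \eqref{poynting} completes the argument. If $0\le\Im k\le1,$ apply
Proposition~\ref{key} with $\kappa=\Re k$ and $F=i(\Im k)U.$ By \eqref{poynting},
$\|F\|_O^2\le\|A(\nu)U\|_\Gamma^2.$ Using \eqref{morawetz}, we get
\[
\|U\|_\Gamma^2\le2C_\delta\|A(\nu)U\|_\Gamma^2+C\delta\|U\|_\Gamma^2.
\]
Choose $\delta$ so that $C\delta\le\frac12,$ and let $k_0=\kappa_\delta+1.$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{helm}]
The variational problem is uniquely solvable for each $k>0$ and depends
continuously on $k.$ It therefore suffices to treat large $k,$ and by density we
may take $f\in C_c^\infty(O).$ Write $\Gamma=\pa O.$ As $\pa_\nu u\in L^2(\Gamma),$
the theorem of Ne\v cas \cite[Theorem~4.24]{Mc} gives $u|_\Gamma\in H^1(\Gamma).$
Green's representation formula and the nontangential estimates for layer
potentials \cite{Ve,CGLS} then show that $u$ and $\nabla u$ are regular.

Take $p=0$ and $U=(ku,-i\,du).$ This satisfies the equations of
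Proposition~\ref{key} with $\kappa=k$ and $F=(f,0),$ and
$|A(\nu)U|^2=|\pa_\nu u|^2+k^2|u|^2.$ Green's identity reads
\[
\int_O\big(|\nabla u|^2-k^2|u|^2\big)=\int_Of\bar u+\int_\Gamma(h+iku)\bar u.
\]
Its imaginary part gives
$\|A(\nu)U\|_\Gamma^2\le C(\|h\|_\Gamma^2+\|f\|_O\|U\|_O).$ In the present case
\[
\tr\Theta=|U|^2+(N-1)\big(k^2|u|^2-|\nabla u|^2\big).
\]
We integrate the divergence of $\Theta(\cdot,x)$ over $O,$ using \eqref{cons},
and estimate the last term by Green's identity. For $k\ge1$ the result is
$\|U\|_O^2\le C(\|U\|_\Gamma^2+\|f\|_O^2).$ Proposition~\ref{key} now yields
\[
\|U\|_O^2\le C_\delta'\big(\|h\|_\Gamma^2+\|f\|_O^2+\|f\|_O\|U\|_O\big)+C\delta\|U\|_O^2.
\]
For small $\delta,$ Young's inequality finishes the proof.
\end{proof}

\section{Uniqueness and Uniform Bounds for the Debye Sources}\label{s.debye}

We begin with uniqueness for the fields.

\begin{lemma}\label{uniq}
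If $k\in\Zup,$ a regular outgoing field with zero conductor data vanishes in
$\Omega.$
\end{lemma}

\begin{proof}
By \eqref{datanorm}, $\bE_t=0.$ If $\Im k>0,$ the conclusion follows from
\eqref{poynting}. If $k$ is real and non-zero, the energy flux through large
spheres is zero. The radiation condition then gives
$\int_{|x|=\rho}|U|^2\to0,$ and Rellich's lemma applies.

Let $k=0.$ The extension of $\bE$ by zero is curl free, so it equals $\nabla\phi$
with $\phi$ constant on each component of $D$ and $O(|x|^{-1})$ at infinity.
Since $\bn\cdot\bE$ has mean zero on each component of $\Gamma,$ integration by
parts gives $\int_\Omega|\bE|^2=0.$ Similarly
$\bH=\nabla\phi+\sum c_l\omega_l$ in $\Omega,$ with a new $\phi=O(|x|^{-1}).$ The
conditions $\bn\cdot\bH=0$ and $\sfb=0$ give $\int_\Omega|\bH|^2=0.$
\end{proof}

The following lemma is a quantitative form of the energy argument used in
\cite{EG} to prove that the representation is injective.

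\begin{lemma}\label{contract}
For $k\in\Zup,$ each of $\bu_\pm,$ $\bv_\pm$ and $\bj$ has norm at most
$\|\cI(k)\bs\|_\Gamma.$ The operator $\cI(k)$ is injective.
\end{lemma}

\begin{proof}
We have $P(\bn)=2\Re\langle\bu,\bv\rangle,$ so \eqref{poynting} gives
$\pm\Re\int_\Gamma\langle\bu_\pm,\bv_\pm\rangle\ge0.$ By \eqref{jump}, $\bu-\bv$
does not jump. Hence
\begin{equation}\label{chain}
\|\bu_-+\bv_-\|_\Gamma\le\|\bu_--\bv_-\|_\Gamma=\|\bu_+-\bv_+\|_\Gamma
\le\|\bu_++\bv_+\|_\Gamma.
\end{equation}
The bounds follow, since $2\bj=(\bu_-+\bv_-)-(\bu_++\bv_+).$ If $\cI(k)\bs=0,$
then $\bj=0,$ which gives $\bs=0$ when $k\ne0.$ When $k=0$ it gives $\bj_H=0.$ The
equations $\bu_+=\bv_+=0$ then become
$\nabla_\Gamma G_0r=\nabla_\Gamma G_0q=0,$ and \eqref{gradiso} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) The dependence on $k$ is entire by \eqref{rep}. The map $\bs\mapsto\bj$ is
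compact from $\cX$ to $L^2_t,$ because $L^2(\Gamma)$ embeds compactly in
$H^{-1}(\Gamma)$ and $\cH$ is finite dimensional. By Lemma~\ref{layer} and the
remarks following it, $\cQ(k)$ and $\cI(k)$ differ by compact operators from
\begin{align*}
\cQ_*\bs&=\big(-G_0\Delta_\Gamma G_0r,\ (\tfrac12-K_0)q,\ \iota\bj_H\big),\\
\cI_*\bs&=-\nabla_\Gamma G_0r+\bn\times\nabla_\Gamma G_0q+\bj_H.
\end{align*}
Here $\iota:\cH\to\bbC^{2g}$ is any isomorphism. These two operators are
invertible, by Lemma~\ref{layer}, \eqref{hodge} and \eqref{gradiso}. Thus
$\cQ(k)$ and $\cI(k)$ have index zero, and $\cQ(k)-\cQ(0)$ is compact.

Lemma~\ref{contract} shows that $\cI(k)$ is invertible. If $\cQ(k)\bs=0,$ the
exterior field vanishes by Lemma~\ref{uniq}. Then $\cI(k)\bs=0,$ and $\bs=0.$ So
$\cQ(k)$ is invertible too. Given a regular outgoing field, there is exactly one
$\bs$ with the same conductor data, and by Lemma~\ref{uniq} it represents that
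field.

(ii) On the compact set $\Zup\cap\{|k|\le k_0\}$ the estimate follows from (i)
and continuity. For $|k|\ge k_0$ we use \eqref{jump}, Theorem~\ref{trace} on both
sides of $\Gamma,$ and Lemma~\ref{contract}:
\[
\|r\|_\Gamma+\|q\|_\Gamma\le C\sum_\pm\|(\bE_\pm,\bH_\pm)\|_\Gamma
\le C\sum_\pm\big(\|\bu_\pm\|_\Gamma+\|\bv_\pm\|_\Gamma\big)\le C\|\cI(k)\bs\|_\Gamma.
\]
The bound for $\bj$ is part of Lemma~\ref{contract}.

For the lower bound, fix $k$ and take $\bs_i=(r_i,0,0),$ where the $r_i$ are
orthonormal in $L^2_0.$ Compact operators send this sequence to a null sequence.
Hence $\limsup\|\cI(k)\bs_i\|_\Gamma\le\|\cI_*\|,$ whereas $\|\bs_i\|_k\ge1.$

(iii) By (ii), the definition of $\Lambda(k),$ and \eqref{datanorm},
\[
\|\bs\|_k\le C\big(\|\bu_+\|_\Gamma+\|\bv_+\|_\Gamma\big)\le
C(1+\Lambda(k))\|\cQ(k)\bs\|_k.
\]
The sequence $\bs_i$ shows in the same way as before that
$\|\cQ(k)^{-1}\|\ge c.$ For $k\in\Zup,$ the kernels $kg_k$ and
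$\nabla(g_k-g_0)$ are bounded by $C|k|/|x|.$ Schur's test and Lemma~\ref{layer}
then give $\|\bv_+\|_\Gamma\le C(1+|k|)\|\bs\|_k.$ Since every regular outgoing
field is represented, $\Lambda(k)\le C(1+|k|)\|\cQ(k)^{-1}\|.$
\end{proof}

\section{The Exceptional Sets on a Torus}\label{s.torus}

We now prove Theorem~\ref{torus}. The obstacle is a long pipe with a double
wall, and the exceptional wave number comes from a resonance of the gap between
the walls.

Let $(\rho,\varphi,z)$ be cylindrical coordinates, and set
\[
(\rho_0,\rho_1,\rho_2,\rho_3)=(3,7,15,19).
\]
Let $\Sigma_L$ be a smooth, U-shaped, simply connected region in the half plane
$\rho>0.$ For $0\le z\le L$ it consists of the strips $\rho_0<\rho<\rho_1$ and
$\rho_2<\rho<\rho_3.$ These are joined below $z=0$ and are closed separately
above $z=L,$ by pieces whose shapes do not depend on $L.$ Rotating $\pa\Sigma_L$
about the $z$-axis gives a smooth torus $\Gamma_L.$ The space $\cH$ is spanned by
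$\bBeta=e_\varphi/\rho$ and $\bn\times\bBeta.$ Throughout this section
$\Im k>0.$

\subsection{Reduction to a scalar function}

By Theorem~\ref{main} there are unique sources $\bs(k),$ holomorphic in $k,$ with
$\bE_{+,t}=\bBeta.$ The exterior field is determined by this condition. The
interior field is determined by $\bu_--\bv_-=\bu_+-\bv_+,$ in view of
\eqref{poynting}. Now $\bBeta$ is invariant under rotations about the axis, and
odd under reflections in planes containing it. By uniqueness the same holds for
$\bE_\pm,$ and so
\[
\bE_\pm=w_\pm(\rho,z)\frac{e_\varphi}{\rho},\qquad
\bv_\pm=\frac{\pa_nw_\pm}{ik}\frac{e_\varphi}{\rho}.
\]
The functions $w_\pm$ solve
\begin{equation}\label{scalar}
\nabla\cdot(\rho^{-1}\nabla w)+k^2\rho^{-1}w=0,\qquad
w_+=1,\quad\pa_nw_--ikw_-=\pa_nw_+-ikw_+\ \text{ on }\pa\Sigma_L,
\end{equation}
where $\nabla=(\pa_\rho,\pa_z).$ We have $\bn\cdot\bE_+=0,$ and
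$\bn\cdot\bH_+=0$ by \eqref{stokes}. Also $\nabla_\Gamma\cdot\bE_{+,t}=0.$ The
current is $\bj=(w_--1)\bBeta,$ which is pointwise orthogonal to
$\bn\times\bBeta.$ Thus $\bj_H=0$ precisely when
\[
F_L(k)=\int_{\pa\Sigma_L}(w_--1)\frac{ds}{\rho}
\]
vanishes. At such a $k,$ the pair $(r,q)$ is a non-zero null vector of both
scalar systems, so $k\in E_+\cap F_+.$ It remains to find a zero of $F_L.$

\subsection{The limit of a long pipe}

Let $w^\infty_\pm(\rho)$ solve \eqref{scalar} for the two infinite strips, with
finite energy per unit length, and put
\[
F_\infty(k)=\sum_{i=0}^3\frac{w^\infty_-(\rho_i)-1}{\rho_i}.
\]

\begin{lemma}\label{long}
As $L\to\infty,$ $F_L(k)=LF_\infty(k)+O(L^{1/2}),$ locally uniformly in
$\Im k>0.$
\end{lemma}

\begin{proof}
We use the norm
$\|\phi\|^2=\int(|\nabla\phi|^2+|\phi|^2)\rho^{-1}d\rho\,dz.$ Let $a_-(w,\phi)$
and $a_+(w,\phi)$ be the integrals of
$(\nabla w\cdot\nabla\bar\phi-k^2w\bar\phi)\rho^{-1}$ over $\Sigma_L$ and over its
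complement in the half plane. For every $\phi$ of finite norm,
\begin{equation}\label{weak}
a_-(w_-,\phi)+a_+(w_+,\phi)-ik\int_{\pa\Sigma_L}(w_--1)\bar\phi\,\frac{ds}\rho=0.
\end{equation}
After division by $-ik,$ the forms $a_\pm$ have coercive real parts, uniformly in
$L,$ and the boundary form is non-negative. The same holds for the radial
problem, so $w^\infty_\pm$ exist and are unique. The trace and extension
operators for $\Sigma_L$ are bounded uniformly in $L.$

Let $\vartheta(z)$ be a cutoff supported in $(0,L),$ equal to $1$ on $[1,L-1],$
with derivative bounded independently of $L.$ Subtract from \eqref{weak} the
corresponding identity for $w_\pm^\infty,$ tested with $\vartheta\phi.$ The
errors $e_\pm=w_\pm-\vartheta w^\infty_\pm$ then satisfy
\[
a_-(e_-,\phi)+a_+(e_+,\phi)-ik\int_{\pa\Sigma_L}e_-\bar\phi\,\frac{ds}\rho=O(\|\phi\|),
\]
because all the omitted terms are supported near the two ends. On $\pa\Sigma_L$
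we have $e_+=1-\vartheta,$ and this function has an extension $\varepsilon$ of
norm $O(1).$ Taking $\phi=e_+-\varepsilon$ outside $\Sigma_L$ and $\phi=0$ inside
gives $\|e_+\|=O(1).$ Taking $\phi$ to be an extension of $e_-$ then gives
$\|e_-\|=O(1).$ Thus $e_-$ is bounded in $L^2(\pa\Sigma_L),$ and the lemma follows
from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The radial problem at high frequency}

Write $w^\infty_\pm=\rho^{1/2}y_\pm$ and $\beta_i=\rho_i^{-1/2}.$ Then
\[
y''+\Big(k^2-\frac3{4\rho^2}\Big)y=0,\qquad y_+(\rho_i)=\beta_i,\qquad
F_\infty=\sum_i\beta_i\big(y_-(\rho_i)-\beta_i\big).
\]
Take $k=\pi(\ell+\frac14)+\kappa,$ where $\ell\to\infty$ through the integers and
$\kappa$ stays in a compact subset of the open upper half plane. With
$t=e^{i\kappa}$ we have $|t|<1,$ $e^{4ik}=-t^4$ and $e^{8ik}=t^8.$

By the standard Hankel asymptotics, on each interval in $[3,19]$ the functions $y$
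and $y'/k$ are given, up to $O(1/\ell),$ by combinations of $e^{\pm ik\rho}.$ For
$\rho\ge19,$ $y_+$ is a multiple of $\rho^{1/2}H^{(1)}_1(k\rho).$ For $\rho\le3$ it
is a multiple of $\rho^{1/2}J_1(k\rho),$ which near $\rho=3$ is asymptotic to a
multiple of $e^{-ik(\rho-3)}+t^6e^{ik(\rho-3)}.$ Solving the three exterior
Dirichlet problems, we find that the values of $y_+-\pa_ny_+/ik$ at the $\rho_i$
converge to
\[
W_0=\frac{2\beta_0t^6}{1+t^6},\qquad
W_1=\frac{2t^8(\beta_2-t^8\beta_1)}{1-t^{16}},\qquad
W_2=\frac{2t^8(\beta_1-t^8\beta_2)}{1-t^{16}},\qquad W_3=0.
\]
Inside each wall, the impedance condition at one face prescribes the amplitude
of the wave leaving that face. Hence
\[
y_-(\rho_0)\to\tfrac12(W_0-t^4W_1),\qquad y_-(\rho_1)\to\tfrac12(W_1-t^4W_0),
\]
and likewise for $\rho_2$ and $\rho_3.$ It follows that $F_\infty$ converges,
locally uniformly in $\kappa,$ to
\[
F_*(t)=\tfrac12\big[(\beta_0-t^4\beta_1)W_0+(\beta_1-t^4\beta_0)W_1
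+(\beta_2-t^4\beta_3)W_2\big]-\sum_i\beta_i^2.
\]
This function is holomorphic for $|t|<1,$ real for real $t,$ and negative at
$t=0.$ Since the $\beta_i$ are decreasing,
\[
\lim_{t\uparrow1}(1-t^{16})F_*(t)=
(\beta_1-\beta_2)(\beta_0-\beta_1+\beta_2-\beta_3)>0.
\]
So $F_*$ has a zero in $(0,1),$ corresponding to a $\kappa$ on the positive
imaginary axis. By Hurwitz's theorem $F_\infty,$ which is holomorphic and not
identically zero, has a zero in the open upper half plane. By Lemma~\ref{long}
and Hurwitz's theorem again, so does $F_L$ for all large $L.$ This proves
Theorem~\ref{torus}. \qed

\section{Conclusions}

With its $2g$ harmonic unknowns retained, the Debye source system is uniquely
solvable on every Lipschitz surface and at every $k\in\Zup.$ The sources are
controlled by the tangential fields with a constant of optimal order in $k$
(Theorem~\ref{main}). The harmonic unknowns cannot simply be set to zero, even on
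a smooth torus (Theorem~\ref{torus}). The underlying estimate gives sharp high
frequency bounds for the Maxwell and Helmholtz impedance problems, with neither
smoothness nor star-shapedness assumed (Theorems~\ref{trace} and~\ref{helm}).

Some points remain. We have not estimated $\Lambda(k),$ which depends on the
trapping of waves by the obstacle, and the two bounds in Theorem~\ref{main}(iii)
may differ by a factor of $1+|k|.$ On a non-smooth surface we have shown that the
system is of the second kind only after preconditioning by $\cQ(0)^{-1}.$
Finally, the exceptional wave number in Theorem~\ref{torus} has positive
imaginary part, and we do not know whether $E_+$ or $F_+$ can contain a real
point.

\end{document}
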